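\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Syz}{Syz}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[A Strong Lefschetz Theorem with Matrix Coefficients]{A Strong Lefschetz Theorem with Matrix Coefficients for Artinian Gorenstein Algebras of Codimension Three}
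\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every graded artinian Gorenstein algebra of codimension three, in every characteristic, has the Strong Lefschetz Property once the linear form is replaced by a square matrix of linear forms. It follows that every level Hilbert function of codimension three is flawless and has a differentiable first half, which solves a problem of Boij, Migliore, Mir\'o-Roig, Nagel and Zanello. It also follows that all codimension three Gorenstein algebras have the Sperner property, and we determine exactly when their syzygy bundles are semistable. In characteristic zero and socle degree $e$, we deduce that an ordinary general linear form has maximal rank outside a range of fewer than $\sqrt{2e+2}$ central degrees.
\end{abstract}

\maketitle

\section{Introduction}

A graded artinian algebra $A$ has the Weak Lefschetz Property (WLP) if multiplication by some linear form has maximal rank in each degree. It has the Strong Lefschetz Property (SLP) if the same is true for all powers of the form. Much of the interest in these properties comes from what they imply. They control the Hilbert function of $A$, the Hilbert functions of its ideals and quotients, and the number of generators that an ideal of $A$ can need (see \cite{HMMNWW}).

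It has long been asked whether the Gorenstein algebras of codimension $3$ have these properties in characteristic zero. The WLP is known for complete intersections \cite{HMNW}, for certain Hilbert functions and Betti tables \cite{J,MZ,RZ}, and in socle degree at most $6$ \cite{BMMNZ}. The SLP is known in socle degree at most $5$ \cite{BMMNZ} and when the Hilbert function is bounded by $6$ \cite{AAISY}. In positive characteristic both properties can fail.

Boij, Migliore, Mir\'o-Roig, Nagel and Zanello showed in \cite[Corollary 2.6]{BMMNZ} that a positive answer would reach well beyond the Gorenstein case. Let $(h_0,\dots,h_e)$ be the Hilbert function of a level algebra of codimension $3$. The WLP for Gorenstein algebras would make its first half differentiable. The SLP would give
\begin{equation}\label{eq:flawless}
h_i\le h_j\qquad\text{for all } i\le j\le e-i ,
\end{equation}
so that in particular the Hilbert function would be \emph{flawless}, i.e., $h_i\le h_{e-i}$ for $i\le e/2$. They raised the problem of proving these two statements unconditionally in characteristic zero. Both are theorems of Stanley \cite{St} for Gorenstein algebras of codimension $3$, and of Hausel \cite{Ha} for monomial level algebras. An arbitrary level Hilbert function of codimension $3$, however, need not even be unimodal \cite{Za}.

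Our first aim is to prove a form of the SLP that holds for \emph{every} Gorenstein algebra $A$ of codimension $3$, in \emph{every} characteristic. If $e$ is the socle degree of $A$, Theorem~\ref{thm:main} provides an $r\times r$ matrix $L$ of linear forms such that
\[
\times L^{e-2i}\colon A_i^{\,r}\longrightarrow A_{e-i}^{\,r}
\]
is bijective for all $i\le e/2$. The usual SLP is the case $r=1$. We do not assert that one can take $r=1$, and in positive characteristic one cannot always do so.

Our second aim is to draw the consequences, for which the size of the matrix is irrelevant. We obtain both statements about level Hilbert functions, in all characteristics (Corollary~\ref{cor:level}). We show that no ideal of $A$ needs more than $\max_i\dim A_i$ generators, which is the Sperner property (Corollary~\ref{cor:sperner}). We show that the syzygy bundle of $A$ is semistable exactly when no minimal generator of the defining ideal has degree greater than $(e+3)/2$ (Corollary~\ref{cor:semistable}). Finally we return to ordinary linear forms. In characteristic zero, for every level algebra of codimension $3$ and with $n=\lceil e/2\rceil$, a general linear form is injective on all components of degree at most $n-\sqrt n$ (Theorem~\ref{thm:scalar}). For Gorenstein algebras, the WLP is the same statement with $n-1$ in place of $n-\sqrt n$.

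The advantage of matrices is that their failure always has a witness. By the theory of noncommutative rank \cite{DM,DW,FR,Ki}, if no matrix of linear forms is injective in a given degree, then some subspace loses dimension when it is multiplied by all linear forms. The absence of such subspaces is the matching property that Harima, Wachi and Watanabe \cite{HWW} derived for complete intersections from the Eisenbud--Green--Harris conjecture. Forms with noncommutative coefficients also appear in a recent preprint on that conjecture \cite{OAI}. We use neither result. Instead we show that a witness singles out a plane curve $g=0$, and that the failure passes from $S/I$ to the smaller Gorenstein algebra $S/(I:g^2)$. The construction of the curve is special to three variables, and the theorem is false in four.

\section{Matrices of linear forms and reduction to a dimension count}

Let $k$ be an algebraically closed field of any characteristic, let $S=k[x,y,z]$, and let $\mathfrak m=(x,y,z)$. Ideals are homogeneous unless we say otherwise. For a graded module $M$ we write $h_M(p)=\dim_kM_p$ and $\Delta h_M(p)=h_M(p)-h_M(p-1)$. The \emph{socle} of $M$ is $0:_M\mathfrak m$. An artinian algebra $S/I$ is \emph{level of socle degree $e$} if its socle is nonzero and lies in degree $e$, and it is \emph{Gorenstein} if moreover the socle is one-dimensional. We allow $I$ to contain linear forms, so the codimension is at most $3$.

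By Macaulay duality, the Gorenstein quotients of socle degree $e$ are the algebras $A_F=S/I$ attached to nonzero linear maps $F\colon S_e\to k$, where
\[
I_p=\{u\in S_p \mid F(uS_{e-p})=0\}.
\]
For $A=A_F$, the pairings $A_p\times A_{e-p}\to k$ given by $F(uv)$ are perfect. If $f\notin I$ is a form, then $S/(I:f)$ is the Gorenstein algebra of socle degree $e-\deg f$ attached to $u\mapsto F(fu)$.

An $r\times r$ matrix $L$ of linear forms acts on columns of elements of $M$. This gives an $S$-linear endomorphism of $M^r$, with components $\times L\colon M_p^r\to M_{p+1}^r$. We say that a statement holds for a \emph{general matrix} if, for each sufficiently large $r$, it holds on a nonempty Zariski open set of such matrices. Finitely many statements of this kind hold simultaneously, and they hold for the transpose $L^t$ as well. A general matrix has $\det L\ne0$.

\begin{definition}
A graded artinian algebra $A$ has the \emph{matrix SLP} if there are an integer $r\ge1$ and an $r\times r$ matrix $L$ of linear forms such that $\times L^{j-i}\colon A_i^r\to A_j^r$ has maximal rank for all $i\le j$. We then call $L$ a \emph{Lefschetz matrix} for $A$.
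\end{definition}

If $A$ is Gorenstein of socle degree $e$, it is enough to check the pairs with $i+j=e$. Indeed, every other map is the first or the last factor of one of these.

\begin{example}\label{ex:char2}
Let $A=S/(x^2,y^2,z^2)$ in characteristic $2$. Every linear form has square zero, so $A$ fails the WLP. For $L=x\,\mathrm{Id}+yC+zD$, with $C$ and $D$ constant matrices, the kernel of $\times L\colon A_1^r\to A_2^r$ is isomorphic to the kernel of $CD+DC$. If
\[
L=\begin{bmatrix}x&y\\ z&x\end{bmatrix},
\]
then $CD+DC=\mathrm{Id}$, and $L^3=xyz\,\mathrm{Id}$ over $A$. Thus $L$ is a Lefschetz matrix.
\end{example}

We will use the following linear analogue of Hall's marriage theorem.

\begin{theorem}[\cite{DM,DW,Ki}]\label{thm:hall}
Let $\varphi_1,\dots,\varphi_s\colon V\to W$ be linear maps of finite-dimensional vector spaces such that
\[
\dim\bigl(\varphi_1(U)+\dots+\varphi_s(U)\bigr)\ge\dim U
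\]
for every subspace $U\subseteq V$. Then for every positive integer $r\ge\dim W$ there are $r\times r$ matrices $C_1,\dots,C_s$ over $k$ such that $\sum_a\varphi_a\otimes C_a\colon V^r\to W^r$ is injective.
\end{theorem}

When $\dim V=\dim W$, the hypothesis is King's semistability condition \cite{Ki}. The conclusion for some $r$ follows from the description of semi-invariants in \cite{DW} (see also \cite{FR}), and the bound on $r$ is \cite[Theorem 1.8]{DM}. The general case reduces to this one: replace $V$ by $V\oplus V'$, where $\dim V'=\dim W-\dim V$, and add a basis of $\Hom_k(V',W)$ to the list of maps, extending all maps by zero. Note also that the hypothesis is necessary, since $\sum_a\varphi_a\otimes C_a$ sends $U^r$ into $(\sum_a\varphi_a(U))^r$.

The next lemma is Hausel's argument \cite{Ha}, in the form used in \cite[Section 2]{BMMNZ}.

\begin{lemma}\label{lem:hausel}
Assume that for each Gorenstein quotient of $S$ of socle degree $e$, a general matrix is a Lefschetz matrix. Let $B=S/J$ have no socle in degrees less than $e$. Then, for a general matrix $L$, the map $\times L^{j-i}\colon B_i^r\to B_j^r$ is injective whenever $i\le j\le e-i$.
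\end{lemma}

\begin{proof}
Choose a basis $F_1,\dots,F_t$ of the linear maps $S_e\to k$ that vanish on $J_e$. A nonzero element $u\in B_p$ with $p\le e$ satisfies $uS_{e-p}\ne0$. Hence $B\to\prod_sA_{F_s}$ is injective in degrees at most $e$. Now take $L$ to be a Lefschetz matrix for all the $A_{F_s}$.
\end{proof}

Theorem~\ref{thm:hall} concerns maps that depend linearly on $L$. To handle powers we use the familiar device of reading the SLP of $A$ as the WLP of the algebras $A[w]/(w^s)$ (see \cite{HMMNWW}). Gorenstein duality then puts the obstruction in a symmetric form.

\begin{proposition}\label{prop:count}
Let $A=A_F$ have socle degree $e$, and let $0\le i<j$ with $i+j=e$. The following are equivalent:
\begin{itemize}
\item[(a)] $\times L^{j-i}\colon A_i^r\to A_j^r$ is bijective for some $r$ and some $L$;
\item[(b)] for every $r\ge\dim_kA$, this map is bijective on a nonempty open set of $r\times r$ matrices $L$;
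\item[(c)] whenever subspaces $\overline U_a\subseteq \overline U'_a\subseteq A_a$, for $i\le a\le j$, satisfy $\overline U_j=\overline U'_j=0$ and
\begin{equation}\label{eq:orth}
\begin{aligned}
F(\overline U_a\,\overline U'_{e-a})&=0&&(i\le a\le j),\\
F(S_1\,\overline U_a\,\overline U'_{e-1-a})&=0&&(i\le a<j),
\end{aligned}
\end{equation}
we have
\[
\sum_{a=i}^{j-1}\bigl(\dim \overline U_a+\dim \overline U'_a\bigr)\le\sum_{a=i}^{j-1}h_A(a).
\]
\end{itemize}
\end{proposition}

\begin{proof}
The spaces $V=\bigoplus_{a=i}^{j-1}A_a$ and $W=\bigoplus_{a=i+1}^{j}A_a$ are dual to each other by means of $F$. Let $\varphi_1,\varphi_2,\varphi_3\colon V\to W$ be multiplication by $x,y,z$, and put
\[
\varphi_4(u_i,\dots,u_{j-1})=(u_{i+1},\dots,u_{j-1},0).
\]
If $L=xC_1+yC_2+zC_3$ and $C_4=-\mathrm{Id}$, then $\sum_s\varphi_s\otimes C_s$ is the map
\[
(u_i,\dots,u_{j-1})\longmapsto(Lu_i-u_{i+1},\ \dots,\ Lu_{j-2}-u_{j-1},\ Lu_{j-1}).
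\]
Its kernel is isomorphic to the kernel of $\times L^{j-i}$ on $A_i^r$. Moreover, if $\sum_s\varphi_s\otimes C_s$ is injective for some choice of the four matrices, then by openness we may take $C_4$ invertible. After multiplying all four on the left by $-C_4^{-1}$ we have $C_4=-\mathrm{Id}$. By Theorem~\ref{thm:hall}, each of (a) and (b) is therefore equivalent to
\begin{equation}\label{eq:hall}
\dim\textstyle\sum_s\varphi_s(U)\ge\dim U\quad\text{for all subspaces }U\subseteq V.
\end{equation}

Call a pair $(U,U')$ of subspaces of $V$ \emph{orthogonal} if $U'$ annihilates $\sum_s\varphi_s(U)$. Explicitly, for all $u\in U$, $v\in U'$ and $\ell\in S_1$,
\[
\sum_{a=i}^{j-1}F(\ell\,u_av_{e-1-a})=0\qquad\text{and}\qquad\sum_{a=i+1}^{j-1}F(u_av_{e-a})=0 .
\]
Then \eqref{eq:hall} says that $\dim U+\dim U'\le\dim V$ for all orthogonal pairs. Condition (c) says the same for the orthogonal pairs of graded subspaces with $U\subseteq U'$. It remains to show that the maximum of $\dim U+\dim U'$ is attained by a pair of the latter kind.

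Among the maximizing pairs choose $(U,U')$ with $\dim U$ least, and let $(T,T')$ be any maximizing pair. The pairs $(U\cap T,U'+T')$ and $(U+T,U'\cap T')$ are orthogonal, and their four dimensions add up to twice the maximum. So both are maximizing. Hence $U\subseteq T$, and then $T'\subseteq U'$ because $(U,U'+T')$ is orthogonal.

Orthogonality is symmetric, so we may take $(T,T')=(U',U)$. This gives $U\subseteq U'$. Orthogonality is also preserved by the automorphism of $V$ that multiplies each $A_a$ by $\lambda^a$, for $\lambda\in k^*$. Taking $(T,T')$ to be the image of $(U,U')$, we see that $U$ and $U'$ are invariant under all these automorphisms. Thus they are graded.
\end{proof}

We also need a version of \cite[Lemma 2.4]{BMMNZ}, which rests on Iarrobino's method \cite{Ia} of adding powers of linear forms to the dual generator. For $i\le e/2$, consider the bilinear form
\[
H_F(u,v)=F(v^tL^{e-2i}u),\qquad u,v\in S_i^r .
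\]
Its rank is the rank of $\times L^{e-2i}\colon A_i^r\to A_{e-i}^r$, where $A=A_F$.

\begin{lemma}\label{lem:points}
Fix $e$ and $i<e/2$. If Proposition~\ref{prop:count}(a) holds for all $A_F=S/I$ of socle degree $e$ with $I_i=0$, then it holds for all $A_F$ of socle degree $e$.
\end{lemma}

\begin{proof}
We use induction on $\dim I_i$. Suppose that $I_i\ne0$, so that also $I_{e-i}\neq0$. Choose $P\in k^3$ at which some form of $I_i$ and some form of $I_{e-i}$ do not vanish, and put $F'(f)=F(f)+f(P)$. The pairing $S_i\times S_{e-i}\to k$ changes by the rank one form $u(P)v(P)$, and by the choice of $P$ its rank goes up by one. Thus $h_{A_{F'}}(i)=h_{A_F}(i)+1$. By induction there is a matrix $L$ with $\rank H_{F'}=r\,h_{A_F}(i)+r$. The form
\[
H_{F'}(u,v)-H_F(u,v)=v(P)^tL(P)^{e-2i}u(P)
\]
has rank at most $r$, so $\rank H_F\ge r\,h_{A_F}(i)$.
\end{proof}

\section{Plane curves and the matrix SLP}

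For a set of points in $\mathbb P^2$, the first difference of the Hilbert function does not increase once the ideal has begun. Davis \cite{Da} showed that two equal consecutive positive values force a common factor. We first prove that an injective matrix is enough for the same conclusions.

Let $\cO=\cO_{\mathbb P^2}$ and let $\Omega(1)$ be the kernel of $S_1\otimes\cO\to\cO(1)$. Its fiber at a point is the space of linear forms vanishing there, and $\bigwedge^2(\Omega(1))\cong\cO(-1)$. For $B=S/J$ we have the Koszul complex
\begin{equation}\label{eq:koszul}
B_{p-1}\otimes\cO(-1)\xrightarrow{\ \alpha\ }B_p\otimes\Omega(1)\xrightarrow{\ \beta\ }B_{p+1}\otimes\cO .
\end{equation}
At the point $x=y=0$ the maps are $\alpha(u)=xu\otimes y-yu\otimes x$ and $\beta(u\otimes\ell)=\ell u$. Put $\cC_p=\coker\alpha$ and $\cE_p=\ker\beta/\im\alpha\subseteq\cC_p$.

\begin{lemma}\label{lem:davis}
Let $B=S/J$ and $p\ge0$. Assume that $J_{p+1}\ne0$ and that a general matrix is injective on $B_{p-1}^r$. Then $\alpha$ is injective, the sheaves $\cC_p$ and $\cE_p$ are torsion-free, and
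\[
\Delta h_B(p)-\Delta h_B(p+1)=\rank\cE_p\ge0 .
\]
If this number is zero, then the greatest common divisor of $J_{p+1}$ has degree $\Delta h_B(p)$.
\end{lemma}

\begin{proof}
Fix $L$ injective on $B_{p-1}^r$ with $\det L\neq0$. Suppose that $\alpha$ is not injective on the fiber at $P$, and choose coordinates with $P=[0:0:1]$. Then $xu=yu=0$ for some nonzero $u\in B_{p-1}$. For $c\in k^r$ we get $L(uc)=zu\,L(P)c$, so $L(P)$ is invertible. Thus the degeneracy locus of $\alpha$ is a closed set that misses the curve $\det L=0$, and it must be finite. Consequently $\alpha$ is injective, and $\cC_p$ is locally free outside a finite set and has local projective dimension at most $1$. It is therefore torsion-free, and so is its subsheaf $\cE_p$.

The cokernel of $S_p\otimes\Omega(1)\to S_{p+1}\otimes\cO$ is $\cO(p+1)$. Hence $\coker\beta=\cO_Z(p+1)$, where $Z\ne\mathbb P^2$ is the scheme defined by $J_{p+1}$. Counting ranks gives
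\[
\rank\cE_p=2h_B(p)-h_B(p-1)-h_B(p+1).
\]
If this is zero, then $\cE_p=0$ and \eqref{eq:koszul} resolves $\cO_Z(p+1)$. The first Chern class of this sheaf is then $h_B(p)-h_B(p-1)$. It is also the degree of the divisorial part of $Z$, which is the degree of the greatest common divisor of $J_{p+1}$.
\end{proof}

The next proposition produces the curve. It says that an algebra whose Hilbert function is still increasing has a quotient that behaves like a set of points in uniform position: its Hilbert function is of decreasing type, in the sense of \cite{MR}. We use the convention $S_p=0$ for $p<0$.

\begin{proposition}\label{prop:curve}
Let $b\ge 0$, and let $U\subseteq S_b$ be a subspace with
\[
\dim S_{b+1}/S_1U>\dim S_b/U.
\]
Then there are an ideal $J\supseteq U$ and a nonzero form $g\in J$, of degree $\gamma\ge1$, such that $B=S/J$ has the following properties:
\begin{itemize}
\item[(a)] a general matrix is injective on $B_p^r$ for all $p\le b$;
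\item[(b)] $2h_B(i)\ge\dim S_i-\dim S_{i-2\gamma}$ for $0\le i\le b$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $J$ maximal among the ideals that contain $U$ and satisfy $\Delta h_{S/J}(b+1)>0$. Then $\mathfrak m^{b+2}\subseteq J\ne S$. Let $\gamma\ge1$ be the initial degree of $J$, and let $0\neq g\in J_\gamma$. If $N$ is a nonzero ideal of $B$, then $\Delta h_{B/N}(b+1)\le0$ by maximality, and so
\begin{equation}\label{eq:strict}
\Delta h_N(b+1)>0 .
\end{equation}
In particular, $B$ has no socle in degrees at most $b$. Applying \eqref{eq:strict} to the ideals generated by subspaces of $B_b$, we see from Theorem~\ref{thm:hall} that a general matrix $L$ is injective on $B_b^r$. The kernel of $L$ is a submodule of $B^r$, and a nonzero element of degree less than $b$ has a nonzero multiple in degree $b$. This proves (a).

Next we claim that if $N\neq0$ is generated in degrees at most $p$, where $p\le b$, then
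\begin{equation}\label{eq:strict2}
\Delta h_N(p+1)>0 .
\end{equation}
Otherwise (a) gives $LN_p^r=N_{p+1}^r$. Multiplying by $S_{b-p}$ we obtain $LN_b^r=N_{b+1}^r$, contrary to \eqref{eq:strict}.

Now let $\gamma-1\le p\le b$. By Lemma~\ref{lem:davis} we have $\Delta h_B(p)\ge\Delta h_B(p+1)$. Suppose that equality holds, and let $f$ be the greatest common divisor of $J_{p+1}$. Then $\deg f=\Delta h_B(p+1)$, and $J_q\subseteq(f)$ for all $q\le p+1$. If $f\notin J$, then $\deg f\le p$, and the nonzero ideal $N=fB$ satisfies $h_N(q)=h_B(q)-h_{S/(f)}(q)$ for $q\le p+1$. This gives
\[
\Delta h_N(p+1)=\Delta h_B(p+1)-\deg f=0,
\]
contrary to \eqref{eq:strict2}. Hence $f\in J$, and $\deg f=\gamma$.

Thus for $\gamma-1\le p\le b$ we have either $\Delta h_B(p)>\Delta h_B(p+1)$ or $\Delta h_B(p)=\gamma$. Since $\Delta h_B(b+1)\ge1$, descending induction yields $\Delta h_B(p)\ge\min\{\gamma,b+2-p\}$ in this range. For $0\le p<\gamma$ we have $\Delta h_B(p)=p+1$. Therefore, for $i\le b$,
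\[
h_B(i)\ge\sum_{p=0}^i\min\{p+1,\ i+1-p,\ \gamma\}
=\sum_{s=1}^{i+1}\min\{\lceil s/2\rceil,\gamma\}.
\]
Twice the last sum is at least $\sum_{s=1}^{i+1}\min\{s,2\gamma\}=\dim S_i-\dim S_{i-2\gamma}$, which proves (b).
\end{proof}

It remains to see how an obstruction passes to the multiples of $g$. By a \emph{chain} in a graded module $M$, from degree $i$ to degree $d$, we mean a family of subspaces $U_a\subseteq Y_a\subseteq M_a$, for $i\le a\le d$, such that $Y_i=M_i$ and $S_1U_{a-1}\subseteq Y_a$ for $a>i$. Its \emph{cost} is $\sum_{a=i}^d\dim Y_a/U_a$.

\begin{lemma}\label{lem:chain}
Let $(U_a,Y_a)$ be a chain in $S$ from degree $i$ to degree $d$, of cost $c$. Let $B=S/J$, where $J\supseteq U_b$ for some $b$ with $i\le b\le d$, and let $g\in J$ be a nonzero form. Let $L$ be a matrix such that $\times L^{b-i}$ is injective on $B_i^r$. Then there is a subspace $X\subseteq (g)_i^r$, of codimension at most $r(c-h_B(i))$, with $L^{d-i}X\subseteq U_d^r$.
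\end{lemma}

\begin{proof}
For a chain in any module $M$, consider the subspace
\[
X(M)=\{u\in M_i^r\mid L^{a-i}u\in U_a^r\ \text{ for }i\le a\le d\}.
\]
Once the conditions in degrees less than $a$ hold, $L^{a-i}u$ lies in $Y_a^r$. So the condition in degree $a$ consists of $r\dim Y_a/U_a$ linear equations, and the codimension of $X(M)$ is at most $r$ times the cost.

Intersecting the given chain with $(g)$ gives a chain in $(g)$, of cost $c_1$, say. Taking images gives a chain in $S/(g)$, of cost $c_2=c-c_1$. The composite
\[
(S/(g))_i^r\longrightarrow B_i^r\xrightarrow{\ \times L^{b-i}\ }B_b^r
\]
has rank $r\,h_B(i)$, and it vanishes on $X(S/(g))$ because $U_b\subseteq J$. Hence $c_2\ge h_B(i)$, and $X=X((g))$ has codimension at most $rc_1\le r(c-h_B(i))$.
\end{proof}

\begin{theorem}\label{thm:main}
In any characteristic, every graded artinian Gorenstein quotient $A$ of $k[x,y,z]$ has the matrix SLP. More precisely, for every $r\ge\dim_kA$, the Lefschetz matrices for $A$ form a nonempty open subset of the space of $r\times r$ matrices of linear forms.
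\end{theorem}

\begin{proof}
We use induction on the socle degree $e$, the case $e=0$ being trivial. Write $A=A_F=S/I$ and $h_a=h_A(a)$. Fix $0\le i<j$ with $i+j=e$. We must verify the equivalent conditions of Proposition~\ref{prop:count}. By Lemma~\ref{lem:points} we may assume that $I_i=0$, so that $h_i=h_j=\dim S_i$.

Suppose that condition (c) fails for subspaces $\overline U_a\subseteq\overline U'_a$ of dimensions $s_a$ and $s'_a$. Thus $s_j=s'_j=0$ and
\begin{equation}\label{eq:excess}
\sum_{a=i}^{j-1}(s_a+s'_a-h_a)>0 .
\end{equation}
Let $U_a\subseteq U'_a\subseteq S_a$ be the preimages of these subspaces. For $i\le a\le j$ put
\[
Y_a=\{f\in S_a\mid F(fU'_{e-a})=0\},\qquad
Y'_a=\{f\in S_a\mid F(fU_{e-a})=0\}.
\]
These have codimensions $s'_{e-a}$ and $s_{e-a}$ in $S_a$. By \eqref{eq:orth}, both $(U_a,Y_a)$ and $(U'_a,Y'_a)$ are chains in $S$ starting in degree $i$, and
\begin{equation}\label{eq:jumps}
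\dim Y_a/U_a=h_a-s_a-s'_{e-a}=\dim Y'_{e-a}/U'_{e-a}.
\end{equation}

\smallskip
\emph{The curve.} The sum in \eqref{eq:excess} equals $\sum_{b=i}^{j-1}(s_{e-1-b}+s'_b-h_b)$. So there are $b$ and $d$ between $i$ and $j-1$ with
\[
b+d=e-1\qquad\text{and}\qquad s_d+s'_b>h_b=h_{d+1}.
\]
Since $S_1\overline U_d$ annihilates $\overline U'_b$, it has dimension at most $h_{d+1}-s'_b<s_d$. Hence no matrix is injective on $A_d^r$. On the other hand, the induction hypothesis allows us to apply Lemma~\ref{lem:hausel} to $A$, with $e-1$ in place of $e$. It shows that a general matrix is injective on $A_d^r$ if $2d+1\le e-1$, that is, if $d<b$. We conclude that $b\le d$. Furthermore,
\[
\dim S_{b+1}/S_1U'_b\ \ge\ \dim S_{b+1}/Y'_{b+1}=s_d\ >\ h_b-s'_b=\dim S_b/U'_b .
\]
Apply Proposition~\ref{prop:curve} to $U'_b$. We obtain $B=S/J$ and a form $g\in J$ of degree $\gamma\ge1$, where $J\supseteq U'_b\supseteq U_b$.

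\smallskip
\emph{An upper bound for the rank on multiples of $g$.} Stop the chain $(U_a,Y_a)$ in degree $d$ and the chain $(U'_a,Y'_a)$ in degree $b$, and call their costs $c$ and $c'$. Since $e-b=d+1$, equations \eqref{eq:jumps} and \eqref{eq:excess} give
\[
c+c'=\sum_{a=i}^{j}(h_a-s_a-s'_{e-a})<h_j=\dim S_i .
\]
Let $L$ be a general matrix. Both chains pass through degree $b$, and both $L^{b-i}$ and $(L^t)^{b-i}$ are injective on $B_i^r$. So Lemma~\ref{lem:chain} applies to the first chain with $L$ and to the second with $L^t$. It gives subspaces $X,X'\subseteq(g)_i^r$, of codimensions at most $r(c-h_B(i))$ and $r(c'-h_B(i))$, with
\[
L^{d-i}X\subseteq U_d^r\qquad\text{and}\qquad (L^t)^{b-i}X'\subseteq (U'_b)^r .
\]
For $u\in X$ and $v\in X'$, we get from \eqref{eq:orth} that
\[
H_F(u,v)=F\Bigl(\bigl((L^t)^{b-i}v\bigr)^t\,L\,\bigl(L^{d-i}u\bigr)\Bigr)=0 .
\]
Let $\rho$ be the rank of the restriction of $H_F$ to $(g)_i^r$. It is at most the sum of the codimensions of $X$ and $X'$. Using Proposition~\ref{prop:curve}(b), we find
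\begin{equation}\label{eq:upper}
\rho\le r\bigl(c+c'-2h_B(i)\bigr)<r\bigl(\dim S_i-2h_B(i)\bigr)\le r\dim S_{i-2\gamma}.
\end{equation}

\smallskip
\emph{The contradiction.} Since $\rho\ge0$, inequality \eqref{eq:upper} forces $2\gamma\le i$. Then $g^2\notin I$, and $A'=S/(I:g^2)$ is Gorenstein of socle degree $e-2\gamma<e$. For $u,v\in S_{i-\gamma}^r$ we have $H_F(gu,gv)=F(g^2v^tL^{j-i}u)$. So $\rho$ is the rank of
\[
\times L^{j-i}\colon (A'_{i-\gamma})^r\longrightarrow (A'_{j-\gamma})^r .
\]
By induction this map is bijective, and the Hilbert function of $A'$ is nondecreasing up to degree $i-\gamma$. Also $(I:g^2)_{i-2\gamma}=0$, because $I_i=0$. Therefore
\[
\rho=r\,h_{A'}(i-\gamma)\ge r\,h_{A'}(i-2\gamma)=r\dim S_{i-2\gamma}.
\]
This contradicts \eqref{eq:upper} and completes the proof.
\end{proof}

\begin{example}
The theorem fails in four variables, by the mechanism of Ikeda's example \cite{Ik}. Let $F$ be the linear map on quintics in $k[x_1,\dots,x_4]$ that takes the value $1$ on $x_1x_3^3x_4$ and $x_2x_3x_4^3$, and $0$ on all other monomials. Let $A=A_F$, and let $U\subseteq A_2$ be spanned by $x_1x_3,x_1x_4,x_2x_3,x_2x_4$. In the inverse system, $U$ corresponds to the space of all cubics in the last two variables, and $A_1U$ to the space of all quadrics in these variables. Thus $\dim U=4$ and $\dim A_1U=3$. Since $\dim A_2=\dim A_3$, no matrix has maximal rank from degree $2$ to degree $3$.
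\end{example}

\section{Level Hilbert functions, syzygy bundles and the WLP}

Theorem~\ref{thm:main} removes the hypothesis from Lemma~\ref{lem:hausel}, and we obtain a statement about arbitrary ideals in three variables.

\begin{corollary}\label{cor:inj}
Let $B=S/J$ have no socle in degrees less than $e$. Then, for a general matrix $L$, the map $\times L^{j-i}\colon B_i^r\to B_j^r$ is injective whenever $i\le j\le e-i$.
\end{corollary}

In particular, any graded quotient $B$ of $S$ with $h_B(i)>h_B(j)$ for some $i<j$ has a nonzero socle element of degree less than $i+j$.

We can now prove both conclusions of \cite[Corollary 2.6]{BMMNZ} in codimension $3$. Recall that a sequence is \emph{differentiable} if its first difference is the Hilbert function of a standard graded algebra.

\begin{corollary}\label{cor:level}
Let $(h_0,\dots,h_e)$ be the Hilbert function of an artinian level algebra of codimension at most $3$, and let $n=\lceil e/2\rceil$.
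\begin{itemize}
\item[(1)] The sequence $(h_0,\dots,h_n)$ is differentiable. Conversely, every differentiable sequence $(h_0,\dots,h_n)$ with $h_1\le3$ arises in this way.
\item[(2)] We have $h_i\le h_j$ for all $i\le j\le e-i$. In particular, the Hilbert function is flawless.
\end{itemize}
\end{corollary}

\begin{proof}
Part (2) follows from Corollary~\ref{cor:inj} by comparing dimensions.

For (1), write the algebra as $B=S/J$ and let $\gamma$ be the initial degree of $J$. A general matrix is injective on $B_p^r$ for $p<n$, so $\Delta h_B(p)\ge0$ for $p\le n$. We have $\Delta h_B(p)=p+1$ for $0\le p<\gamma$, and by Lemma~\ref{lem:davis} the function $\Delta h_B$ is nonincreasing from $\gamma-1$ to $n$. These are Macaulay's conditions for $(\Delta h_B(0),\dots,\Delta h_B(n))$ to be the Hilbert function of a quotient of $k[x,y]$.

Conversely, let $C$ be a quotient of $k[x,y]$ whose Hilbert function is the first difference of the given sequence. Since $z$ is a non-zerodivisor on $C[z]$, the truncation of $C[z]$ after degree $e$ is level. Its Hilbert function begins with $(h_0,\dots,h_n)$.
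\end{proof}

\begin{remark}
The range in \eqref{eq:flawless} cannot be enlarged, as compressed Gorenstein algebras show. Some bound on the codimension is also needed: truncating Stanley's Gorenstein algebra with Hilbert function $(1,13,12,13,1)$ from \cite{St} gives the level Hilbert function $(1,13,12,13)$, which is not flawless.
\end{remark}

Watanabe \cite{Wa} showed that the WLP implies the Sperner property. His argument works equally well with matrices.

\begin{corollary}\label{cor:sperner}
Let $A$ be a graded artinian Gorenstein algebra of codimension at most $3$. Then every ideal of $A$, homogeneous or not, can be generated by $\max_ih_A(i)$ elements.
\end{corollary}

\begin{proof}
Let $L$ be a Lefschetz matrix. The Hilbert function of $A$ is unimodal, so the kernel of $L$ on $A^r$ has dimension $r\max_ih_A(i)$. For any ideal $N$,
\[
r\dim N/\mathfrak mN\le\dim N^r/LN^r=\dim\ker(L|_{N^r})\le r\max_ih_A(i).\qedhere
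\]
\end{proof}

\begin{remark}
By extension of scalars, Corollaries~\ref{cor:level} and~\ref{cor:sperner} hold over every field. Theorem~\ref{thm:main} holds over every infinite field, since its conclusion is the nonvanishing of a polynomial in the coefficients of $L$.
\end{remark}

For an artinian ideal $I\subseteq S$ with minimal generators of degrees $d_1,\dots,d_m$, the \emph{syzygy bundle} $\Syz(I)$ is the kernel of $\bigoplus_a\cO(-d_a)\to\cO$. Its first cohomology module is $S/I$. Semistability refers to the slope $\deg/\rank$. Its role in the study of the WLP goes back to \cite{HMNW,BK}, and for monomial ideals it is related to matchings in \cite{CN}.

\begin{corollary}\label{cor:semistable}
Let $A=S/I$ be artinian Gorenstein of socle degree $e$. Then $\Syz(I)$ is semistable if and only if all minimal generators of $I$ have degree at most $(e+3)/2$.
\end{corollary}

\begin{proof}
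Put $\cE=\Syz(I)$ and $q=(e+3)/2$. The minimal free resolution of $A$ is self-dual, so it has the form
\[
0\to S(-2q)\to\bigoplus_aS(d_a-2q)\to\bigoplus_aS(-d_a)\to S.
\]
Comparing degrees gives $\sum_ad_a=(m-1)q$, so $\cE$ has slope $-q$. If some $d_a>q$, a syzygy of degree $2q-d_a<q$ destabilizes $\cE$.

Now assume that all $d_a\le q$. The flat substitution $(x,y,z)\mapsto(x^2,y^2,z^2)$ gives a Gorenstein ideal for which $q$ and the $d_a$ are doubled, and a destabilizing subsheaf pulls back to a destabilizing subsheaf. So we may assume that $q$ is an integer.

Suppose that $\cE$ is not semistable. Let $\cF\neq0$ be the term of its Harder--Narasimhan filtration formed by the factors of slope greater than $-q$, and let $p\in\{q-2,q-1\}$. The factors of $\cE/\cF$ have slope at most $-q$, so $H^0((\cE/\cF)(p))=0$. Hence $H^1(\cF(p))$ is a subspace of $H^1(\cE(p))=A_p$. There are no syzygies of degree less than $q$, so $H^0(\cF(p))=0$. Also $H^2(\cF(p))$ is dual to $\Hom(\cF,\cO(-p-3))$, which vanishes because $-p-3<-q$. By Riemann--Roch,
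\[
h^1(\cF(q-2))-h^1(\cF(q-1))=\deg\cF+q\rank\cF>0 .
\]
Thus $U=H^1(\cF(q-2))\subseteq A_{q-2}$ satisfies $\dim S_1U<\dim U$. Since $(q-2)+(q-1)=e$, this contradicts Theorem~\ref{thm:main}.
\end{proof}

We end by returning to a single linear form. As in \cite{HMNW,BK}, the tool is the Grauert--M\"ulich theorem \cite[Chapter II, \S2.1]{OSS}. It says that in characteristic zero a semistable bundle on $\mathbb P^2$ splits on a general line with degrees $a_1\ge a_2\ge\cdots$ satisfying $a_s-a_{s+1}\le1$. Applying it to the double duals of the Harder--Narasimhan factors gives the following form. Let $\cE$ be a nonzero torsion-free sheaf whose nonzero subsheaves all have slope at most $\mu$. Then the largest degree $a_1$ in the splitting of $\cE$ on a general line satisfies
\begin{equation}\label{eq:GM}
a_1\le\mu+\frac{\rank\cE-1}{2}.
\end{equation}

\begin{theorem}\label{thm:scalar}
Assume that $k$ has characteristic zero. Let $B=S/J$ be level of socle degree $e\ge1$, let $n=\lceil e/2\rceil$, and let $\ell$ be a general linear form. Then $\times\ell\colon B_i\to B_{i+1}$ is injective whenever
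\[
0\le i<n\qquad\text{and}\qquad(n-i+1)^2>i+2 .
\]
In particular, it is injective for all $i\le n-\sqrt n$.
\end{theorem}

\begin{proof}
Suppose that $i<n$ and that no linear form is injective on $B_i$. Then $J_{i+1}\ne0$. Fix $p$ with $i\le p<n$. By Corollary~\ref{cor:inj}, a general matrix $L$ is injective on $B_{p-1}^r$ and on $B_p^r$. So Lemma~\ref{lem:davis} applies to the sheaves $\cE_p\subseteq\cC_p$. We will bound the rank of $\cE_p$ from below.

First we show that all nonzero subsheaves of $\cE_p$ have slope at most $-1$. Let $\cG$ be the cokernel of $L\colon\cO(-1)^r\to\cO^r$. Since $\det L\ne0$, tensoring with $\cG$ preserves short exact sequences whose last term is torsion-free. The sheaf $\cG(-1)$ has no cohomology, while $H^0(\cG)=k^r$ and $H^0(\cG(1))=S_1^r/Lk^r$. From the definition of $\Omega(1)$ we get
\[
H^0(\Omega(1)\otimes\cG)=\ker\bigl(S_1^r\to S_1^r/Lk^r\bigr)=Lk^r\cong k^r .
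\]
It follows that $H^0(\cC_p\otimes\cG)=B_p^r$, and that the map to $H^0(B_{p+1}\otimes\cG)=B_{p+1}^r$ induced by $\beta$ is $\times L$. This map is injective and $\cC_p/\cE_p$ is torsion-free, so $H^0(\cE_p\otimes\cG)=0$. If $\cF\subseteq\cE_p$ has torsion-free quotient, then also $H^0(\cF\otimes\cG)=0$. Since $\cG$ is supported on a curve,
\[
0\ge\chi(\cF\otimes\cG)=r\bigl(\chi(\cF)-\chi(\cF(-1))\bigr)=r(\deg\cF+\rank\cF).
\]
This proves the bound on slopes.

Now let $\Lambda$ be the general line $\ell=0$. The sheaves $\cE_p$, $\cC_p$ and $\cC_p/\cE_p$ are locally free along $\Lambda$, and $\beta$ is surjective at the generic point of $\Lambda$. So $\cE_p|_\Lambda$ is a subbundle of $\cC_p|_\Lambda$, equal to the kernel of the map induced by $\beta$. The computation above, with $\ell$ in place of $L$, identifies $H^0(\cE_p|_\Lambda)$ with the kernel of $\times\ell$ on $B_p$. An element $u$ of this kernel corresponds to the section $u\otimes\ell$.

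Choose $0\ne v\in B_i$ with $\ell v=0$. Since $B$ is level, $u=\ell_1\cdots\ell_{p-i}\,v$ is nonzero for general linear forms $\ell_1,\dots,\ell_{p-i}$. For each $s$ we can write $u=\ell_su'$ with $\ell u'=0$, and then
\[
u\otimes\ell=\ell_su'\otimes\ell-\ell u'\otimes\ell_s .
\]
At the point $\ell=\ell_s=0$, the right-hand side lies in the image of $\alpha$. So $u$ gives a nonzero section of $\cE_p|_\Lambda$ that vanishes at $p-i$ distinct points. Hence $a_1\ge p-i$, and \eqref{eq:GM} with $\mu=-1$ gives
\[
\Delta h_B(p)-\Delta h_B(p+1)=\rank\cE_p\ge2(p-i)+3 .
\]
Sum these inequalities over $i\le p<n$. Since $\Delta h_B(i)\le i+1$ and $\Delta h_B(n)\ge0$, we obtain
\[
i+1\ge(n-i)(n-i+2)=(n-i+1)^2-1 .
\]
This proves the first assertion. If $i\le n-\sqrt n$, then $(n-i+1)^2\ge n+3>i+2$, which gives the second.
\end{proof}

\begin{corollary}
In characteristic zero, let $A$ be a graded artinian Gorenstein algebra of codimension $3$ and socle degree $e$, and let $n=\lceil e/2\rceil$. Then multiplication by a general linear form from $A_i$ to $A_{i+1}$ has maximal rank, except possibly when
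\[
n-\sqrt n<i<e-1-n+\sqrt n .
\]
There are fewer than $\sqrt{2e+2}$ such degrees.
\end{corollary}

\begin{proof}
The map $A_i\to A_{i+1}$ is dual to the map $A_{e-1-i}\to A_{e-i}$, so the first assertion follows from Theorem~\ref{thm:scalar}. The displayed interval is open and has length at most $2\sqrt n-1$. It therefore contains fewer than $2\sqrt n\le\sqrt{2e+2}$ integers.
\end{proof}

\end{document}
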